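\documentclass[leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setup}[theorem]{Set-up}
\numberwithin{equation}{section}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\df}{df}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Asymptotic Chow stability of klt varieties]
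{Asymptotic Chow stability of log terminal KSB-stable varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to Mumford's theorem that asymptotically Chow semistable
varieties have semistable local rings. The canonical model of a threefold of
general type is asymptotically Chow stable if and only if its singularities are
semistable. In any dimension, a canonically polarized or Calabi--Yau variety with
arbitrary klt singularities is uniformly asymptotically Chow stable if and only if
its local rings are uniformly stable. In this generality semistability of the
local rings is not enough.
\end{abstract}

\maketitle

\section{Introduction}

Mumford proposed to construct moduli of polarized varieties $(X,L)$ as quotients of
Chow varieties or Hilbert schemes with their standard linearizations. His method
applies when $(X,L)$ is \emph{asymptotically Chow stable}, that is, when the Chow
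point of the embedding by $|kL|$ is GIT-stable for all sufficiently large and
divisible $k$. The Hilbert points of large degree are then stable too.

This property is known for stable curves \cite{Mum77}, for canonical models of
surfaces \cite{Gie77}, for canonically polarized and Calabi--Yau manifolds
\cite{Don01}, and, by recent work of Li, for K3 surfaces with Du Val singularities
\cite{Li26}. There are also criteria for toric varieties \cite{LY24}. It fails for
some KSB-stable varieties \cite{Oda12}, \cite{WX14}, because of the following local
obstruction.

\begin{definition}\label{def:local}
Let $(A,\fm)$ be a Noetherian local ring of dimension $r\geq1$. A \emph{flag ideal}
is an ideal $\fa=I_0+I_1t+\dots+I_{\rho-1}t^{\rho-1}+(t^\rho)$ of $A[[t]]$, where
$I_0\subseteq\dots\subseteq I_{\rho-1}$ are $\fm$-primary. In terms of its colength
and its Hilbert--Samuel multiplicity, set
\[
\ch(\fa)=\ell(A[[t]]/\fa)-\frac{e(\fa)}{(r+1)!}.
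\]
We call $A$ \emph{$\ep$-stable} if $\ch(\fa)\geq\ep\rho$ for all flag ideals. It is
\emph{semistable} if it is $0$-stable, and \emph{uniformly stable} if it is
$\ep$-stable for some $\ep>0$.
\end{definition}

Semistability is Mumford's notion. He allows all ideals of finite colength, but one
can pass to initial ideals. He showed that the local rings at closed points of an
asymptotically Chow semistable variety are semistable \cite[Prop.~3.12]{Mum77}. Ma
and Smirnov have since developed the local theory extensively \cite{MS25}.

Kov\'acs and Taji \cite{KT26} avoid the obstruction by changing the linearization,
after which every KSB-stable variety becomes GIT-stable. This leaves the original
question: which of them are stable in Mumford's sense? Our first result answers it
for canonical models of threefolds.

We work in characteristic zero, and the varieties in this introduction have
dimension $n\geq2$. A local ring is called \emph{cDV} if it is regular, or if its
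quotient by some regular sequence is a rational double point.

\begin{theorem}\label{thm:main1}
Let $X$ be the canonical model of a threefold of general type or, more generally, a
klt KSB-stable variety that is cDV at every non-closed point. Then $(X,K_X)$ is
asymptotically Chow stable if and only if $\sO_{X,x}$ is semistable for every closed
point $x$.
\end{theorem}

\subsection{A criterion for arbitrary klt singularities}
For general klt varieties the non-closed points also matter. The \emph{uniform}
asymptotic Chow stability in the next statement asks for a definite lower bound on
Chow weights (Definition~\ref{def:uniform}). It implies asymptotic Chow stability.

\begin{theorem}\label{thm:main2}
Let $(X,L)$ be a polarized klt variety with $K_X\sim_\bQ\kappa L$ and $\kappa\geq0$.
Then $(X,L)$ is uniformly asymptotically Chow stable if and only if $\sO_{X,\xi}$ is
uniformly stable for every point $\xi$ of positive codimension.
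\end{theorem}

As cDV rings are uniformly stable (Lemma~\ref{lem:cDV}), the stability statements of
Gieseker and Li extend to all dimensions.

\begin{corollary}
Canonically polarized varieties and polarized Calabi--Yau varieties with cDV
singularities are asymptotically Chow stable.
\end{corollary}

\subsection{Overview of the proof}
The Chow weight of a filtration of $H^0(kL)$ is an integral over its levels
$\lambda$. The integrand compares the codimension $c(\lambda)$ of a linear system with
the volume $v(\lambda)$ lost to its base conditions. For a subsystem of small
codimension on a curve, $c$ is the length of the base scheme, and the comparison is
local. In higher dimensions base schemes need not be finite, and they occur at every
scale between $1$ and $k$. We proceed in three steps.

In \S\ref{s:layers} we treat a range of levels of a single scale, with error
$o(k^{n-1})$. After reduction modulo one prime $p$, Frobenius produces the term
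$\frac12K_X$, a Kawamata covering accounts for negative discrepancies, and repeated
extraction of $p$-th roots gives a strict gain. In \S\ref{s:small} we sum over all
scales, by induction on a generic hyperplane section. Only a finite base scheme is
left over, and Definition~\ref{def:local} applies to it. We conclude in
\S\ref{s:final}.

Several ingredients have precedents. The language of filtrations is that of
\cite{BC11}, \cite{BHJ17}. Frobenius powers are a known route to Lech-type
inequalities \cite{Han03}, and roots of ideals come from the theory of test ideals
\cite{BMS08}. Linear series are bounded by repeated subtraction of a divisor in
\cite{YZ18}.

\subsection{Optimality of the hypotheses}
Theorem~\ref{thm:main1} does not extend verbatim to all klt varieties.

\begin{theorem}\label{thm:example}
There is a klt KSB-stable threefold $X$ whose local rings at all points of positive
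codimension are semistable, but such that $(X,kK_X)$ is Chow unstable for all
sufficiently large and divisible $k$.
\end{theorem}

We do not treat KSB-stable varieties that are not klt, and we do not claim that our
bound on $k$ is effective or uniform in families.

\section{Preliminaries and background}

Ground fields are algebraically closed. The letter $C$ denotes positive constants
that may change from line to line. They, the symbols $O$ and $o$, and the phrase
``$k\gg0$'' never depend on the filtration under consideration. We omit $d\lambda$
from integrals, and $\int$ means $\int_0^\infty$.

\subsection{Filtrations and Chow weights}
Here the characteristic is arbitrary. Let $X$ be a normal projective variety of
dimension $n$ and $L$ a very ample divisor. Put $R_k=H^0(kL)$, $R=\bigoplus R_k$,
$N_k=\dim R_k$ and $\Psi_k=k^n(L^n)/n!$.

A \emph{filtration of level $k$} is a system of subspaces $F_\lambda R_{mk}$, for
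$m\geq1$ and $\lambda\geq0$, increasing in $\lambda$, with
$F_\lambda R_{mk}\cdot F_{\lambda'}R_{m'k}\subseteq F_{\lambda+\lambda'}R_{(m+m')k}$.
We require that $R_k$ have a basis with rational weights, the smallest equal to $0$,
whose elements of weight $\leq\lambda$ span $F_\lambda R_k$. The filtration is
\emph{generated} if it is the smallest one with given $F_\bullet R_k$. Set
\begin{gather*}
c(\lambda)=\codim F_\lambda R_k,\qquad
v(\lambda)=\lim_m m^{-n}\codim F_{m\lambda}R_{mk},\qquad \psi=\Psi_k-v,\\
d=c-v,\qquad g=c-\frac{N_k}{\Psi_k}v,\qquad w=\int c,\qquad \Ch(F)=\int g .
\end{gather*}
Let $\rho$ be the largest weight. For $0\leq s<n$, let $\rho_s$ be the least
$\lambda\geq0$ such that the base locus of $F_\lambda R_k$ has dimension $<s$. We call
$F$ \emph{$\eta$-small} if $c(0)\leq\eta k^n$. Weights can be rescaled. They can also
be \emph{shifted} by a rational $\mu\geq0$: the filtration $F_{\lambda+m\mu}R_{mk}$
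has the functions $c(\lambda+\mu)$ and $v(\lambda+\mu)$.

For generated $F$, the number $(n+1)!\int v$ is Mumford's multiplicity. His criterion
\cite[Thm.~2.9]{Mum77} says that $(X,kL)$ is Chow stable (resp.\ semistable) if and
only if $\Ch(F)>0$ (resp.\ $\geq0$) for all generated $F$ with $w>0$.

\begin{definition}\label{def:uniform}
$(X,L)$ is \emph{uniformly asymptotically Chow stable} if there is an $\ep>0$ such
that $\Ch(F)\geq\ep\big(w/k+\sum_sk^s\rho_s\big)$ for all sufficiently large and
divisible $k$ and all filtrations $F$ of level $k$.
\end{definition}

For an $\mathbb R$-divisor $M$ on a normal birational model of $X$, write
$\psi(M)=\lim m^{-n}h^0(mM)=\operatorname{vol}(M)/n!$. Birational pullbacks are
suppressed from the notation. By the theory of Okounkov bodies \cite{LM09},
\cite{KK12}, \cite{BC11}, $\psi(M)^{1/n}$ is concave on big divisors. Moreover, for
$\lambda>0$ the limit $v(\lambda)$ exists, $\psi(\lambda)^{1/n}$ is concave, and
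$\psi(\lambda)$ is the volume of a convex body in $[0,Ck]^n$ containing at least
$\dim F_\lambda R_k$ lattice points. Therefore
\begin{equation}\label{eq:crude}
d(\lambda)\geq-Ck^{n-1}\qquad(\lambda>0).
\end{equation}

A filtration is \emph{divisorial} if
$F_\lambda R_{mk}=\{s:\nu_\alpha(s)\geq mb_\alpha-\lambda\text{ for all }\alpha\}$
for finitely many $\bQ$-valued divisorial valuations $\nu_\alpha$ and rational numbers
$b_\alpha>0$. On a normal model carrying these divisors, let $G_\lambda$ be the
smallest effective $\mathbb R$-divisor with $\nu_\alpha(G_\lambda)\geq b_\alpha-\lambda$
for all $\alpha$. Its coefficients are convex and non-increasing in $\lambda$, and
$F_{m\lambda}R_{mk}=H^0(m(kL-G_\lambda))$.

\begin{lemma}[cf.~{\cite[\S5]{BHJ17}}]\label{lem:sat}
For every filtration $F$ there is a divisorial filtration $F'$ of the same level with
$c'\leq c$, $v'\geq v$ and $\rho_s'=\rho_s$ for all $s$.
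\end{lemma}

\begin{proof}
We may assume that $F$ is generated and has integer weights. Let $I_i$ be the base
ideal of $F_iR_k$ and $\fa=\sum I_it^i$. The Rees valuations of $\fa$ are
$\mathbb G_m$-invariant, so the conditions $st^i\in\overline{\fa^m}$ define a
divisorial filtration $F'\supseteq F$. The ring
$\bigoplus_mH^0(\overline{\fa^m}(mkL))$ is finite over the Rees algebra of $F$, and in
large degrees the quotient is $t$-torsion. It thus has length $O(m^n)$ in degree $m$.
Hence $\int v'=\int v$, and $v'=v$. Finally, integral closure does not change the
restriction of an ideal to a line $\{x\}\times\mathbb A^1$, so the base loci agree.
\end{proof}

\begin{lemma}\label{lem:Mac}
There is an integer $a$ such that, with $P(j)=\binom{j-a+n}{n}$, the ratio
$\dim Q_j/P(j)$ is non-increasing in $j\geq a$ for every graded quotient $Q$ of $R$.
\end{lemma}

\begin{proof}
The ring $R$ is a module over a polynomial ring in $n+1$ variables, generated in
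degrees $\leq a$ for some $a$. Passing to an initial module, we replace $Q$ by a sum of
shifted quotients by monomial ideals. The proportion of the monomials of degree $i$
lying outside a monomial ideal is non-increasing in $i$, and so is
$\binom{j-a'+n}{n}/P(j)$ in $j$ for $a'\leq a$.
\end{proof}

\subsection{Stability of local rings}
All rings here are excellent and contain $\bQ$. Following \cite{MS25}, a local ring of
dimension $r\geq1$ is \emph{Lech-stable} if $e(I)\leq r!\,\ell(A/I)$ for all
$\fm$-primary $I$. Part (1) below is Mumford's argument for adding a variable, and (2)
adapts Kempf's rationality argument \cite{Kem78}.

\begin{lemma}\label{lem:ascent}
\begin{enumerate}
\item If $z\in\fm$ is a nonzerodivisor and $A/(z)$ is $\ep$-stable (resp.\
Lech-stable), then so is $A$.
\item If $A\to A'$ is flat and local with regular closed fibre, and $A$ is
$\ep$-stable, then so is $A'$.
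\end{enumerate}
\end{lemma}

\begin{proof}
(1) The initial ideal $\bigoplus\fa_iz^i$ of $\fa$ has the same colength and no smaller
multiplicity, and $\fa_0$ has the same $\rho$ as $\fa$. The $m$-th power of the initial
ideal contains $\fa_i^mz^{mi}$, so its colength is at most $m$ times the sum of the
colengths of the $\fa_i^m$. Hence $\ch(\fa)\geq\sum\ch(\fa_i)\geq\ep\rho$. The same
argument works for Lech-stability.

(2) By (1) and completion we may assume that $A'=A\widehat\otimes_KK'$ for an extension
of coefficient fields. Suppose that $\ch(\fa)<\ep\rho$ for a flag ideal
$\fa\supseteq\fm^N$ of $A'$. By generic flatness, multiplicity is constructible in
families of ideals. So after specializing we may take $K'/K$ finite and Galois.

A weighted basis of $A'/\fm^NA'$, with weights $\geq0$, generates together with $\fm^N$
a flag ideal $\mathfrak b$. Let $\Phi$ be the sum of the weights minus
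$e(\mathfrak b)/(r+1)!+\ep\rho(\mathfrak b)$. For a fixed basis, $\rho(\mathfrak b)$ is
the least weight of a unit. The colength of $\mathfrak b^m$ is the least total weight of
a basis of $A'/\fm^{Nm}A'$ made of multiples of $m$-fold products of generators. It is
thus a minimum of linear functions of the weights, with coefficients $O(m^{r+1})$.

Consequently $\Phi$ extends to a continuous, convex, homogeneous, Galois-invariant
function on the complete CAT(0) space of filtrations of $A'/\fm^NA'$ with real weights
$\geq0$. It is negative on the orbit of $\fa$, hence at the circumcentre of this orbit,
which is defined over $K$. Approximate its weights by rational numbers and rescale. As
the colength of $\mathfrak b$ is at most the sum of the weights, this contradicts the
$\ep$-stability of $A$.
\end{proof}

\begin{lemma}[cf.~\cite{MS25}]\label{lem:cDV}
A cDV ring of dimension $r\geq1$ is Lech-stable and $\frac12$-stable. For ideals $I,I'$
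of finite colength and rational $0\leq x\leq1$,
\begin{equation}\label{eq:Mink}
\lim_m m^{-r}\ell(A/I^{(1-x)m}I'^{\,xm})\leq(1-x)\ell(A/I)+x\ell(A/I').
\end{equation}
\end{lemma}

\begin{proof}
Discrete valuation rings are Lech-stable. On a rational double point, an integrally
closed ideal corresponds to an anti-nef cycle $Z$ on a resolution. Its colength is
$-\frac12Z(Z+K)\geq-\frac12Z^2=\frac12e$, as the canonical cycle $K$ is effective. So
Lech-stability follows from Lemma~\ref{lem:ascent}(1). Minkowski's inequality
$e(II')^{1/r}\leq e(I)^{1/r}+e(I')^{1/r}$ \cite{RS78} then gives \eqref{eq:Mink}.

If $[a,b)$ is a maximal interval on which the $I_i$ of a flag ideal are constant, then
$\fa^m\supseteq I_a^{m-i}I_b^it^{(m-i)a+ib}$ and $\ell(A/I_b)\leq\ell(A/I_a)-1$. By
\eqref{eq:Mink} this interval contributes at least $(b-a)/2$ to $\ch(\fa)$.
\end{proof}

\begin{example}[cf.~\cite{MS25}]\label{ex:cone}
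The surface singularity $\frac1a(1,1)$ is $(1-a/6)$-stable for $a\leq6$. Indeed, we may
assume that $\fa$ is monomial. It is then given by a function $f\geq0$ on the lattice
points of a plane cone, with $f(0)=\rho$ and colength $\sum f$. The number $e(\fa)/3!$
is the integral of the lower convex envelope of $f$. Cut the cone into $a$ unimodular
cones, each with its standard triangulation. The apex lies on $a$ triangles, and every
other vertex on at most $6$. Linear interpolation gives
$e(\fa)/3!\leq\sum f-(1-a/6)\rho$.
\end{example}

\section{Estimates at a single scale}\label{s:layers}

\begin{setup}\label{setup}
$X$ is a projective klt variety of dimension $n$ in characteristic zero, $L$ is very
ample, and $K_X\sim_\bQ\kappa L$ with $\kappa\geq0$. Put $\vartheta_k=1-N_k/\Psi_k$. By
Riemann--Roch $\vartheta_k=n\kappa/2k+O(k^{-2})$, and by definition
\begin{equation}\label{eq:g}
g=(1-\vartheta_k)d+\vartheta_kc=(1-\vartheta_k)\psi-\dim F_\lambda R_k .
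\end{equation}
\end{setup}

Let $n\geq2$. For a filtration of level $k$ and $\tau,\sigma>0$ put
\[
\Omega=\int_0^\tau\big(c(\lambda)-c(\tau)\big),\qquad
\Err=k^{n-1}\Big(\tau\big(c(\sigma)/k^n\big)^{1/2n}+k^{-1/3}(\tau+\sigma)\Big).
\]

\begin{theorem}\label{thm:layer}
The inequality
\[
\int_0^\tau g\ \geq\ \frac\Lambda k\big(\Omega-\beta\tau k^n\big)-C\Err
\]
holds for $k\gg0$ and all $\tau,\sigma>0$ in each of the following situations.
\begin{enumerate}
\item Numbers $\delta,\beta>0$ are given, $\dim F_0R_k\geq\delta k^n$, and $\Lambda$ is
either $0$ or a suitable $\Lambda(\delta,\beta)>0$. Here $C$ depends on $\delta$.
\item A number $\Lambda>0$ is given, $\eta>0$ is fixed and small enough in terms of
$\Lambda$, the filtration is $\eta$-small, and $\beta=\eta/\Lambda$. Here $C$ is
independent of $\Lambda$ and $\eta$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section.

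\subsection{Kawamata coverings and reduction modulo $p$}
Fix a log resolution $Y\to X$ with reduced exceptional divisor $E$. As $X$ is klt, there
is an integer $r\geq3$ with
\begin{equation}\label{eq:klt}
K_Y+\tfrac{r-2}rE\geq K_X .
\end{equation}
By \cite[Thm.~1-1-1]{KMM87} and its proof, there is an abelian covering $f:Y'\to Y$ with
$Y'$ smooth, branched with index $r$ along each component of an snc divisor $E+E'$.
Write $f_*\sO_{Y'}=\bigoplus_\chi\sO_Y(-L_\chi)$. The tautological section of
$f^*L_\chi$ has divisor $f^*(\Theta_\chi+\Theta'_\chi)$, with $\Theta_\chi$ supported on
$E$ and $\Theta'_\chi$ on $E'$. As $\chi$ varies, each coefficient is equidistributed in
$\{0,\frac1r,\dots,\frac{r-1}r\}$. Writing $\bE$ for averages, we get
\begin{equation}\label{eq:cover}
\bE\,\Theta_\chi=\tfrac{r-1}{2r}E,\qquad
\tfrac12K_{Y'}\sim_\bQ f^*\big(\tfrac12K_Y+\bE L_\chi\big).
\end{equation}

Spread these data out over a finitely generated ring. Choose a closed point of odd
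residue characteristic $p$ at which their properties persist, and a valuation ring of
the ground field dominating its local ring. Every flag in $R_k$ specializes to the
residue field. The specialized flag generates a filtration with the same $c$ and no
smaller $v$, because the rank of a set of products can only drop. So it is enough to
prove the theorem in characteristic $p$.

The replacement in Lemma~\ref{lem:sat} lowers $\int_0^\tau g$ by at least
$\int_0^\tau(c-c')$, and lowers $\Omega$ by at most this amount. As $k\geq\Lambda$, we
may also assume that $F$ is divisorial. We put $M_\lambda=kL-G_\lambda$.

\subsection{Frobenius and the defect of a divisor}
This subsection applies to any smooth projective variety $Y$ of dimension $n\geq2$ in
odd characteristic $p$, and in particular to $Y'$.

For a power $q$ of $p$, let $\sE_q$ be the push-forward of $\sO_Y(\frac{1-q}2K_Y)$ by the
$q$-th power Frobenius. This bundle has rank $q^n$ and is self-dual by Grothendieck
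duality, so its determinant is torsion. Fix a very ample $A$ such that $\sE_p^\vee(A)$,
$(p-2)A-\frac{p-1}2K_Y$ and, on our resolution, $A-E$ are globally generated. Fix a
finitely generated group $\Gamma$ of divisors containing all fixed divisors that we use,
and a norm on $\Gamma_{\mathbb R}$.

Call $M=D-G$ \emph{$(k,\delta)$-admissible} if $D\in\Gamma$, $\|D\|\leq k/\delta$, $G$ is
an effective $\mathbb R$-divisor on a normal model over $Y$, and $\psi(M)\geq\delta k^n$.
Constants may depend on $\delta$. We have $H^0(M)=H^0(I(D))$, where $I\subseteq\sO_Y$ is
the ideal of functions vanishing on $G$.

Restriction to general members of $|A|$ shows that adding $B$ to $M$, with
$\|B\|\leq Ck$, changes $h^0$ and $\psi$ by $O(\|B\|k^{n-1})$. Together with the concavity
of $\psi^{1/n}$ this gives
\begin{equation}\label{eq:semi}
\bE\,\psi(M+B)\leq\psi(M+\bE B)+Cb^2k^{n-2}
\end{equation}
for any random $B\in\Gamma_\bQ$ with $\|B\|\leq b\leq k/C$. Let $\bE_t$ denote the average
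over the integers $|t|\leq k^{1/3}$.

\begin{lemma}\label{lem:average}
Let $\sE$ be a fixed vector bundle of rank $s$ with torsion determinant. For admissible
$M$,
\[
\bE_t\,h^0\big(I(D+tA)\otimes\sE\big)\geq s\,h^0(M)-Ck^{n-4/3}.
\]
\end{lemma}

\begin{proof}
Put $h(\mathcal F)=h^0(I(D)\otimes\mathcal F)$ and
$\bar h(\mathcal F)=\bE_th(\mathcal F(tA))$. On line bundles let
$\Delta_Bh(N)=h(N)-h(N-B)$. General sections of base point free divisors $B,B'$ form a
regular sequence on $I$, so the Koszul complex gives
\begin{equation}\label{eq:Koszul}
\Delta_B\Delta_{B'}h\geq0 .
\end{equation}
In particular $\bar h(\sO)\geq h(\sO)$. If $aA-B$ and $aA-B'$ are also free, then
$0\leq\Delta_B\Delta_{B'}\bar h\leq\Delta_{aA}^2\bar h$. The last average telescopes, so
it is $O(k^{n-1}/k^{1/3})$. Hence, on any fixed finite set of line bundles, $\bar h$ is an
affine function of the class modulo torsion, up to $O(k^{n-4/3})$.

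Let $\mathcal F$ be a bundle of rank $u$ with $\mathcal F(aA)$ globally generated. Then
$u-1$ general sections of $\mathcal F(aA)$ are independent in codimension one and at the
associated points of $\sO_Y/I$. So the sequence
$0\to\sO(-aA)^{u-1}\to\mathcal F\to(\det\mathcal F)((u-1)aA)$ is exact, and remains so
after tensoring with $I$. It follows that $h(\mathcal F)\leq\sum h(B_i)$ for $u$ line
bundles $B_i$, independent of $M$, whose sum is $\det\mathcal F$.

Apply this to the cokernel of an embedding of $\sE$ as a subbundle of some
$\sO(a'A)^N$. We obtain
$\bar h(\sE)\geq N\bar h(a'A)-\sum\bar h(B_i)\geq s\bar h(\sO)-Ck^{n-4/3}$.
\end{proof}

Define the \emph{defect} $\df(M)=\psi(M-\frac12K_Y)-h^0(M)$. For fixed $q$ put
\[
M^{[t]}=q(M+tA)-\tfrac{q-1}2K_Y,\qquad
Q_t(M)=H^0(M^{[t]})\big/H^0\big(I(D+tA)\otimes\sE_q\big).
\]
The inclusion used here holds because the Frobenius power $I^{[q]}$ vanishes on $qG$.
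Since $M^{[t]}-\frac12K_Y=q(M+tA-\frac12K_Y)$, Lemma~\ref{lem:average} and \eqref{eq:semi}
give
\begin{equation}\label{eq:Frob}
q^{-n}\,\bE_t\big(\df(M^{[t]})+\dim Q_t(M)\big)\leq\df(M)+C_qk^{n-4/3}.
\end{equation}

\begin{lemma}\label{lem:defect}
For admissible $M$ we have $\df(M)\geq-Ck^{n-4/3}$. If $B\in\Gamma$ is free and
$\|B\|\leq k/C$, then
\begin{equation}\label{eq:double}
\df(M+B)\leq2\df(M)+Ck^{n-4/3}+C\|B\|^2k^{n-2}.
\end{equation}
\end{lemma}

\begin{proof}
Iterate \eqref{eq:Frob} with $q=p$, each time choosing the $t$ with least defect. The
$i$-th divisor $M_i$ satisfies $\|p^{-i}M_i-M\|\leq Ck^{1/3}$, so it is
$(p^ik,\delta/2)$-admissible for $k\gg0$. The errors form a geometric series, whence
$\df(M)\geq p^{-in}\df(M_i)-Ck^{n-4/3}$. As in \eqref{eq:crude},
$\df(M_i)\geq-C(p^ik)^{n-1}$. Now let $i\to\infty$.

By \eqref{eq:semi} and \eqref{eq:Koszul},
$\df(M+B)+\df(M-B)\leq2\df(M)+C\|B\|^2k^{n-2}$. The first assertion for $M-B$ gives
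\eqref{eq:double}.
\end{proof}

\subsection{The exceptional divisors}
Lemma~\ref{lem:defect} involves $K_Y$, whereas we need $K_X$. We recover the difference
after integration over $\lambda$.

For $D\in\Gamma$ let $V=H^0(D-G_\tau)$. An effective $\bQ$-divisor $\Theta$ on $Y$ gives
each $s\in V$ the weight $\min\{\lambda\geq0:\dv(s)+\Theta\geq G_\lambda\}$, which is
convex and non-increasing in $\Theta$. The least total weight of a basis is
\[
w_V(\Theta)=\int_0^\tau\dim V/\big(V\cap H^0(D+\Theta-G_\lambda)\big).
\]
Two flags have a common adapted basis. Using such a basis for the endpoints of a segment,
we see that \emph{$w_V$ is convex and non-increasing}.

\begin{lemma}\label{lem:jump}
Suppose that $\|D-kL\|\leq Ck^{1/3}$. Let $J(\lambda)$ be the codimension of
$V\cap H^0(D+E-G_\lambda)$ in $H^0(D+E-G_\lambda)$. Then $\int_0^\tau J\leq C\Err$.
\end{lemma}

\begin{proof}
For $m\leq k$, the divisor $G_\sigma$ imposes at most $c(\sigma)$ conditions on $R_m$. So
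there is a nonzero $h\in H^0(mL-G_\sigma)$ with
$1\leq m\leq\min\{k,\,C(c(\sigma)^{1/n}+1)\}$. Put $a=\lceil\sqrt{mk}\,\rceil$. We always
have $J\leq Ck^{n-1}$ on $[0,\tau]$. Hence it suffices to prove $J(\lambda)\leq Cak^{n-2}$
for $\lambda\leq\tau-\sigma/a$.

Each component $E_i$ of $E$ has $L^{n-1}\cdot E_i=0$. Therefore
\begin{equation}\label{eq:exc}
h^0(E_i,D')\leq Cak^{n-2}\qquad\text{whenever }\|D'-kL\|\leq Ca.
\end{equation}
Let $S=\{\alpha:\nu_\alpha(E)>\sigma/a\}$ and
\[
U_i(D')=\{s\in H^0(D'):\nu_\alpha(s)\geq b_\alpha-\tau+(i-1)\nu_\alpha(E)
\text{ for all }\alpha\in S\}.
\]
A section in $H^0(D)\cap H^0(D+E-G_\lambda)$ lies in $U_0(D)$, and it satisfies the
conditions defining $V$ for all $\alpha\notin S$. So by \eqref{eq:exc},
$J(\lambda)\leq\dim U_0(D)/U_1(D)+Cak^{n-2}$.

Choose $x,y\in H^0(A)$ with $\nu_\alpha(x)=\nu_\alpha(E)$ and $\nu_\alpha(y)=0$ for all
$\alpha$. For $0\leq i<a$, multiplication by $x^iy^{a-i}$ embeds $U_0(D)/U_1(D)$ into
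$U_i(D+aA)/U_{i+1}(D+aA)$. On the other hand, for $\alpha\in S$ we have
$b_\alpha\leq\nu_\alpha(h)+a\nu_\alpha(E)$. Thus
\[
U_a(D+aA)\supseteq h\cdot H^0(D+aA-mL-2aE).
\]
By \eqref{eq:exc} the right side has codimension at most
$Cmk^{n-1}+Ca^2k^{n-2}\leq Ca^2k^{n-2}$ in $H^0(D+aA)$. So
$a\dim U_0(D)/U_1(D)\leq Ca^2k^{n-2}$.
\end{proof}

\begin{proposition}\label{prop:klt}
In both situations of Theorem~\ref{thm:layer},
\[
\int_0^\tau h^0(M_\lambda)\leq
\int_0^\tau\psi\big(M_\lambda-\tfrac12K_Y-\tfrac{r-1}{2r}E\big)+C\Err .
\]
\end{proposition}

\begin{proof}
The $M_\lambda$ are admissible by \eqref{eq:crude}. The divisor $\Theta_\chi$ is the
average of the reduced divisors $\lfloor\Theta_\chi+\frac irE\rfloor\leq E$, for
$0\leq i<r$. Let $B=\lfloor\Theta_\chi+\frac irE\rfloor-L_\chi$, with $(\chi,i)$ uniformly
random. If $\|D-kL\|\leq Ck^{1/3}$, then
\begin{align*}
\bE\int_0^\tau h^0(D+B-G_\lambda)
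&\leq\bE\int_0^\tau h^0(D-L_\chi+\Theta_\chi-G_\lambda)+C\Err\\
&\leq\frac1{\deg f}\int_0^\tau h^0\big(f^*(D-G_\lambda)\big)+C\Err\\
&\leq\int_0^\tau\psi\big(D-G_\lambda-\tfrac12K_Y-\bE L_\chi\big)+C\Err .
\end{align*}
The first line combines the convexity of $w_V$ with Lemma~\ref{lem:jump}, both for
$D-L_\chi$. The last one is Lemma~\ref{lem:defect} on $Y'$ together with
\eqref{eq:cover}.

Take $D=kL+tA-B'$, where $B'$ is an independent copy of $B$, and average over $t$ and
$B'$. Apply Lemma~\ref{lem:average} with $\sE=\bigoplus\sO(B-B')$ on the left, and
\eqref{eq:semi} on the right. Since $\bE B'+\bE L_\chi=\frac{r-1}{2r}E$, the assertion
follows.
\end{proof}

\subsection{Extracting $p$-th roots}

\begin{lemma}\label{lem:roots}
Suppose that $D-G_\lambda$ is $(k,\delta)$-admissible for $0<\lambda\leq\tau$. Let
$0\neq h\in R_m$, with $1\leq m\leq k$, satisfy $q\dv(h)\geq G_0$ for some $q\geq1$. Put
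$B_i=\lceil m/p^i\rceil L+A$. Then, with $C$ independent of $q$,
\begin{multline*}
\frac1q\int_0^\tau\big(h^0(D-G_\tau)-h^0(D-G_\lambda)\big)\\
\leq C\sum_{p\leq p^i\leq Cm}p^i\int_0^\tau\big(\df(D+B_i-G_\lambda)+Ck^{n-4/3}\big)
+C\tau k^{n-2/3}.
\end{multline*}
\end{lemma}

\begin{proof}
Choose a closed point $z_\alpha\in Y$ in the centre of each $\nu_\alpha$. We construct
nonzero sections $x_i\in H^0(B_i+A)$. Let $x_0$ be $h$ times a general section of $2A$.
Given $x_{i-1}$, multiply it by a general section of a free divisor to obtain
\[
y_i\in H^0\big(pB_i-\tfrac{p-1}2K_Y\big)=H^0(\sE_p(B_i)).
\]
Let $x_i$ be the image of $y_i$ under a general map $\sE_p\to\sO(A)$. As $\sE_p^\vee(A)$
is globally generated, the order of $x_i$ at $z_\alpha$ is at most $1/p$ times that of
$x_{i-1}$. The order of $h$ at any point is at most $Cm$. So for some $e$ with
$p^e\leq Cm$, the section $x_e$ vanishes at no $z_\alpha$.

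Fix $t$, let $V=H^0(D+tA-G_\tau)$, and put $\zeta(\Theta)=w_V(0)-w_V(\Theta)$. This
function is concave and non-decreasing. We have $\zeta(\dv x_e)=0$. Also
$\zeta(\dv x_0)\geq w_V(0)/q$, because $w_V(q\dv h)=0$.

If $s\in V$ satisfies $\dv(s)+\frac1p\dv(y_i)\geq G_\lambda$, then $y_is^p$ defines an
element of $Q_t(D+B_i-G_\lambda)$, formed with the $p$-th power Frobenius. If this element
is zero, then applying $\sE_p\to\sO(A)$ shows that $\dv(sx_i)\geq G_\lambda$. The map
$s\mapsto y_is^p$ is $p$-linear, so counting dimensions gives
\[
\tfrac1p\zeta(\dv x_{i-1})\leq\zeta(\tfrac1p\dv y_i)
\leq\zeta(\dv x_i)+\int_0^\tau\dim Q_t(D+B_i-G_\lambda).
\]
Multiply by $p^i$, sum over $1\leq i\leq e$ and average over $t$. The terms $\dim Q_t$ are
bounded by \eqref{eq:Frob} and Lemma~\ref{lem:defect}. Finally, $w_V(0)$ differs from its
value at $t=0$ by $O(\tau k^{n-2/3})$.
\end{proof}

\begin{proposition}\label{prop:gain}
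Put $\mathcal D=\int_0^\tau\df(M_\lambda)$. Then
$\mathcal D\geq\frac\Lambda k(\Omega-\beta\tau k^n)$ for $k\gg0$ in situation (2) of
Theorem~\ref{thm:layer}, and for some $\Lambda>0$ in situation (1).
\end{proposition}

\begin{proof}
(2) Choose $0\neq h\in H^0(mL-G_0)$ with $m=\lceil C\eta^{1/n}k\rceil$, and apply
Lemma~\ref{lem:roots} with $D=kL$ and $q=1$. Put $m_i=\lceil m/p^i\rceil$.

When $k$ increases to $k+m_i$, the codimension $c$ grows by at most $C\eta m_ik^{n-1}$
(Lemma~\ref{lem:Mac}), and $v$ does not decrease. The defect is $c-v+O(k^{n-1})$, so
\[
\df(M_\lambda+B_i)\leq\df(M_\lambda)+C\eta m_ik^{n-1}+Ck^{n-1}.
\]
Use this when $p^i\leq1/\eta$, and \eqref{eq:double} for the other $i$. For $k\gg0$ we get
\[
\Omega\leq C\eta^{1/n}k\big(\mathcal D+C\tau k^{n-4/3}\big)
+C\eta^{1+1/n}\log(1/\eta)\,\tau k^n .
\]
The bracket is nonnegative by Lemma~\ref{lem:defect}. So for small $\eta$ the right side is
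at most $k\mathcal D/\Lambda+\eta\tau k^n/\Lambda$.

(1) Fix a large power $q$ of $p$ and choose $0\neq h\in H^0(M_0)$. Apply
Lemma~\ref{lem:roots}, with $m=k$, to the divisors $M_\lambda^{[t]}$. Here $k$ and
$G_\lambda$ are replaced by $qk$ and $qG_\lambda$, and for $k\gg0$ the admissibility
constant is independent of $q$. Average over $t$.

By \eqref{eq:double} and \eqref{eq:Frob}, the right side is at most
$Cq^nk\mathcal D+Cq^{n-2}\tau k^n+o(k^n)\tau$. For the left side,
Lemmas~\ref{lem:average} and~\ref{lem:defect} give
\[
\bE_th^0(M_\tau^{[t]})\geq q^nh^0(M_\tau)-o(k^n),\qquad
h^0(M_\lambda^{[t]})\leq q^n\big(h^0(M_\lambda)+\df(M_\lambda)\big)+o(k^n).
\]
Hence $\Omega-\mathcal D\leq Cqk\mathcal D+(C/q)\tau k^n+o(k^n)\tau$. It remains to take
$q>2C/\beta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:layer}}
Take the convex combination of Propositions~\ref{prop:klt} and~\ref{prop:gain} with
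coefficients $\frac{r-2}{r-1}$ and $\frac1{r-1}$. In the latter write $(r-1)\Lambda$ in
place of $\Lambda$; for $\Lambda=0$ use Lemma~\ref{lem:defect} instead. By \eqref{eq:semi},
\[
\int_0^\tau\Big(\psi\big(M_\lambda-\tfrac12(K_Y+\tfrac{r-2}rE)\big)-h^0(M_\lambda)\Big)
\geq\frac\Lambda k(\Omega-\beta\tau k^n)-C\Err .
\]
By \eqref{eq:klt}, the first term of the integrand is at most
\[
\psi(M_\lambda-\tfrac\kappa2L)\leq(1-\tfrac\kappa{2k})^n\psi(M_\lambda)
\leq(1-\vartheta_k)\psi(M_\lambda)+Ck^{n-2}.
\]
We conclude by \eqref{eq:g}.\qed

\section{Small filtrations}\label{s:small}

We return to Set-up~\ref{setup}. For Theorem~\ref{thm:main1} we need to integrate against
a \emph{density}: a non-increasing function $\omega:[0,\infty)\to(0,\infty)$ such that
$\lambda^{2/3}\omega(\lambda)$ is non-decreasing. Constants are densities, and so are shifts
of densities. Writing $|S|=\int_S\omega$, we have
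\begin{equation}\label{eq:density}
|[0,\theta x)|\leq\theta^{1/3}|[0,x)|\qquad(0\leq\theta\leq1).
\end{equation}
Constants will not depend on $\omega$. Put $T=\int(\omega d)$ and $d_-=\max\{-d,0\}$.

\begin{theorem}\label{thm:small}
Assume one of the following.
\begin{itemize}
\item[(U)] The local rings of $X$ of positive dimension are uniformly stable, and $\omega$
is constant.
\item[(D)] All local rings of $X$ are cDV, and $\omega$ is any density.
\end{itemize}
Then there are $\eta_0,C>0$ such that every $\eta_0$-small filtration of level $k\gg0$
satisfies
\begin{equation}\label{eq:a}
\int\omega d_-+|[0,\rho)|+\sum_sk^s|[0,\rho_s)|\leq CT.
\end{equation}
Moreover, given $\theta>0$, after decreasing $\eta_0$ and increasing $k$ we have
\begin{equation}\label{eq:b}
\int\omega c\leq\theta kT .
\end{equation}
\end{theorem}

The replacement in Lemma~\ref{lem:sat} lowers $T$ by at least
$\int\omega(c-c')\geq|[\rho',\rho)|$. So we may assume that $F$ is divisorial and
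nontrivial. Then $\rho=\max b_\alpha$. Let $I_\lambda\subseteq\sO_X$ be the ideal of
$G_\lambda$, and put
\[
c_j(\lambda)=N_j-h^0(jL-G_\lambda),\qquad v_j(\lambda)=\Psi_j-\psi(jL-G_\lambda),\qquad
e_j=c_j-v_{j+1}.
\]
Both $c_j$ and $v_j$ are non-decreasing in $j$, and $v_j/j^n$ is non-increasing.

\subsection{Finite base schemes and the one-dimensional case}\label{ss:finite}
Suppose that $\mu$ is rational and that $I_\mu$ has finite colength, equal to $c(\mu)$. Then
the same holds for all $\lambda\geq\mu$. Rescale so that $\mu$ and the jumps of $I_\lambda$
are integers, and set $\fa=\sum_iI_{\mu+i}t^i$. The coefficient of $t^i$ in $\fa^m$ vanishes
on $mG_{\mu+i/m}$. Hence
\begin{equation}\label{eq:finite}
\int_\mu^\infty d\geq\sum_{x\in X}\ch(\fa_x).
\end{equation}
Suppose moreover that $X$ is cDV. On a maximal interval $[a,b)\subseteq[\mu,\rho)$ where
$I_\lambda$ is constant, \eqref{eq:Mink} gives $d(\lambda)\geq(\lambda-a)/(b-a)$. By
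\eqref{eq:density} the $\omega$-average of this function is at least
$\int_0^1(1-\theta^{1/3})\,d\theta=\frac14$. So
\begin{equation}\label{eq:finiteD}
d\geq0\text{ on }(\mu,\infty),\qquad \int_\mu^\infty(\omega d)\geq\tfrac14|[\mu,\rho)|.
\end{equation}

If $n=1$, then $X$ is smooth. For small $F$ the line bundle $I_0(kL)$ is non-special, so we
can take $\mu=0$. Theorem~\ref{thm:small} then follows from \eqref{eq:finiteD} and
$c\leq\eta_0k$. From now on $n\geq2$.

\subsection{Decomposition into scales}
We will fix a small $\eta>0$, and then a large power of two $j_0$. For powers of two
$j\geq j_0$, let $\lambda_j$ be the least $\lambda\geq0$ with $c_j(\lambda)\leq\eta P(j)$.
Put $\lambda_j=\rho$ for $j<j_0$. By Lemma~\ref{lem:Mac} these numbers are non-increasing.
Set
\[
S_j=[\lambda_j,\lambda_{j/2}),\qquad\gamma_j=j^{n-1}|S_j|,\qquad
\gamma_j^*=\sum_{i\leq j}(i/j)\gamma_i,
\]
with $S_j=\emptyset$ if $j$ is not a power of two.

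\begin{claim}\label{claim:scale}
If $\eta$ is small enough and $j_0$ is large enough in terms of $\eta$, then
$\int_{S_j}\omega e_j\geq\eta(4\gamma_j-\gamma_j^*)$ for all powers of two $j>j_0$.
\end{claim}

\begin{proof}
Assume $S_j\neq\emptyset$, shift so that $\lambda_j=0$, and let $c,v,d,g$ refer to level
$j$. In this proof $C$ is independent of $\eta$. Put $\sigma_l=\lambda_{j/2^l}$. Then
\begin{equation}\label{eq:sigma}
j^{n-1}|[0,\sigma_l)|\leq2^{ln}\gamma_j^*,\qquad c(\sigma_l)\leq C2^{-l}j^n,\qquad
v(\sigma_l)\leq C2^{-l}\eta j^n .
\end{equation}
The first bound follows from the definitions. For the others we may assume that
$i=j/2^l\geq j_0$. The divisor $iL-G_{\sigma_l}$ has a section, so
$c(\sigma_l)\leq N_j-N_{j-i}$. By \eqref{eq:crude}, $v_i(\sigma_l)\leq C\eta i^n$. The third
bound follows, since
$\psi(jL-G_{\sigma_l})^{1/n}\geq\psi(iL-G_{\sigma_l})^{1/n}+\Psi_{j-i}^{1/n}$.

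On $S_j=[0,\sigma_1)$ we have $c\geq c_{j/2}\geq\eta j^n/C$. Fix $l_0\geq1$, independent of
$\eta$, such that $v(\sigma_{l_0})$ is at most half of this bound. Let
$0<\tau\leq\sigma_1$. For $\lambda\leq\tau/2$, concavity of $\psi^{1/n}$ gives
$v(\lambda)-v(\lambda+\frac\tau2)\geq\frac{\tau}{C\sigma_{l_0}}(v(\lambda)-v(\sigma_{l_0}))$.
Thus
\[
\Omega\geq\int_0^{\tau/2}\big(c(\lambda)-c(\lambda+\tfrac\tau2)\big)
\geq\frac{\eta j^n\tau^2}{C\sigma_{l_0}}-2\int_0^\tau|d| .
\]
Put $\Phi(\tau)=j^{1-n}\int_0^\tau e_j$. We have $e_j\geq g-C\eta j^{n-1}$ and, by
\eqref{eq:crude}, $|d|\leq e_j+Cj^{n-1}$. Choose $l$ with $2^{-l/2n}\leq\eta$, and apply
Theorem~\ref{thm:layer}(2) with $\sigma=\sigma_l$. For $j\gg0$ this yields
\[
\Big(1+\frac{2\Lambda}j\Big)\Phi(\tau)\geq
\eta\tau\Big(\frac{\Lambda\tau}{C\sigma_{l_0}}-C\Big)-Cj^{-1/3}\sigma_l .
\]
We also have $\Phi(\tau)\geq-C\tau$. Given $\theta,\theta'\in(0,1)$, take $\Lambda$ large in
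terms of $\theta$, and $j_0$ large in terms of $\Lambda,\eta,\theta'$. Comparing $\tau$ with
$\theta\sigma_{l_0}$ and $\theta'\sigma_l$, we find in every case
\[
\Phi(\tau)\geq4\eta\tau-C\eta\min\{\tau,\theta\sigma_{l_0}\}-C\min\{\tau,\theta'\sigma_l\}.
\]
On $S_j$ the density is a positive superposition of indicator functions of intervals
$[0,\tau)$. So by \eqref{eq:density} and \eqref{eq:sigma},
\[
\int_{S_j}\omega e_j\geq4\eta\gamma_j
-C\big(\eta\,\theta^{1/3}2^{l_0n}+\theta'^{\,1/3}2^{ln}\big)\gamma_j^* .
\]
The claim follows on choosing $\theta,\Lambda,\eta,l,\theta',j_0$ in this order.
\end{proof}

\subsection{The generic hyperplane section}\label{ss:H}
Let $H$ be the geometric generic member of $|L|$, defined over an extension of the ground
field. It satisfies Set-up~\ref{setup} and does not depend on $F$. The universal hyperplane
section is smooth over $X$, and $H$ contains no closed point of $X$. So every local ring of
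$H$ is flat, with regular closed fibre, over the local ring of a non-closed point of $X$.

By Lemmas~\ref{lem:ascent} and~\ref{lem:cDV}, $H$ inherits (U). It satisfies (D) as soon as
$X$ is cDV at its non-closed points. \emph{In this subsection we assume only that
Theorem~\ref{thm:small} holds for $H$.}

Restricting the spaces $H^0(m(jL-G_\lambda))$ to $H$ gives functions $c_j^H$ and $v_j^H$. As
$H$ contains no centre of a $\nu_\alpha$, we have $c_j^H=c_j-c_{j-1}$ for $j\gg0$. This is
the Hilbert function of a quotient of $R$, after extension of scalars. Apply
Lemma~\ref{lem:Mac} to the corresponding function for $mG_\lambda$, in the degrees from $mj$
to $m(j+1)$, and let $m\to\infty$. We get $v_{j+1}-v_j\leq(1+C_1/j)v_j^H$ for a constant
$C_1$. In other words,
\[
e_j-e_{j-1}\geq f_j:=c_j^H-(1+C_1/j)v_j^H .
\]

For $j>j_0$ put $\mu_j=\lambda_i$, where $i$ is the largest power of two with $i<j$. By
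Lemma~\ref{lem:Mac}, $c_j^H(\mu_j)\leq Cc_{j-1}(\mu_j)/j\leq C\eta j^{n-1}$. Fix $\eta$ and
$j_0$ so that Claim~\ref{claim:scale} holds and Theorem~\ref{thm:small}, with
$\theta=1/2C_1$, applies to the restricted filtrations shifted by $\mu_j$. If $T_j^H$ is the
corresponding value of $T$, then
\begin{equation}\label{eq:phi}
\phi_j:=\int_{\mu_j}^\infty\omega f_j\geq\tfrac12T_j^H\geq0,\qquad
\int_{\mu_j}^\infty\omega(f_j)_-\leq C\phi_j .
\end{equation}

Take $\eta_0$ so small that $\lambda_i=0$ for $i\geq k/4$. Then $\mu_j=0$ for $j>k/2$. For
$j_0\leq j\leq k$ define $u_j=e_j1_{S_j}+f_j1_{[\mu_j,\infty)}$, omitting the second term
when $j=j_0$. These functions vanish on $[\rho,\infty)$, and telescoping gives
$d\geq e_k\geq\sum_ju_j$. For every power of two $J$ with $j_0\leq J\leq k$, we have
\begin{equation}\label{eq:pieces}
\begin{gathered}
\sum_{j\leq J}|u_j|\leq CJ^n,\qquad
\int\omega(u_j)_-\leq C(\phi_j+\gamma_j)\quad(j>j_0),\\
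\sum_{j>J}\int\omega u_j\geq\eta\sum_{j>J}(\phi_j+\gamma_j)-\eta\gamma_J^* .
\end{gathered}
\end{equation}
The second bound uses \eqref{eq:crude} and \eqref{eq:phi}. The third follows from
Claim~\ref{claim:scale}, because the sum of the $\gamma_j^*$ over powers of two $j>J$ is at
most $2\sum_{j>J}\gamma_j+\gamma_J^*$.

Put $\Sigma=\sum_{j_0<j\leq k}(\phi_j+\gamma_j)$. For $s\geq1$, a base locus of dimension
$\geq s$ meets $H$ in dimension $\geq s-1$. So \eqref{eq:a} for $H$ gives
$j^{s-1}|[0,\rho_s)|\leq C\phi_j$ for $k/2<j\leq k$. Together with \eqref{eq:pieces} for
$J=j_0$, this shows that
\begin{equation}\label{eq:apriori}
\Sigma+\int\omega d_-+\sum_sk^s|[0,\rho_s)|\leq C\big(\max\{T,0\}+|[0,\rho)|\big).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:small}}
By induction on $n$, the results of \S\ref{ss:H} apply. In view of \eqref{eq:apriori}, the
next claim implies \eqref{eq:a}.

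\begin{claim}
For $k\gg0$ we have $T\geq|[0,\rho)|/C$.
\end{claim}

\begin{proof}
Normalize so that $\rho=1$ and $|[0,1)|=1$. Suppose that $\limsup T\leq0$ along a sequence
with $k\to\infty$. Then $\Sigma\leq C$.

Fix a power of two $J>j_0$ and put $J'=J^{n+1}$. Let $\mu$ be the least level
$\geq\lambda_{J'/2}$ with $c_{J'}^H(\mu)=0$. We have $|[0,\lambda_{J'/2})|\leq\Sigma/J'$.
Moreover, some $j\in(J'/2,J']$ has $\phi_j\leq2\Sigma/J'$. By Lemma~\ref{lem:Mac}, once
$c_j^H(\lambda)$ vanishes it does so for all larger $j$. So \eqref{eq:a} for $H$ gives
$|[0,\mu)|\leq C/J'$.

For $j\geq J'$, both $c_j^H$ and $v_j^H$ vanish on $[\mu,\infty)$. Hence $c_j(\mu)$ is
constant for these $j$. This means that $I_\mu$ has finite colength $c(\mu)\leq N_{J'}$, so
\S\ref{ss:finite} applies. Also, the $u_j$ with $j>J'$ vanish on $[\mu,\infty)$. Since
$\gamma_{J'}^*\leq CJ/J'+\sum_{J<j\leq J'}\gamma_j$, we obtain from \eqref{eq:pieces}
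\begin{equation}\label{eq:tail}
\int_0^\mu(\omega d)\geq-\frac CJ-C\sum_{J<j\leq J'}(\phi_j+\gamma_j).
\end{equation}

We assert that there is an $\ep>0$ such that, along a subsequence,
\begin{equation}\label{eq:head}
\int_\mu^\infty(\omega d)\geq\ep/4\qquad\text{for each large $J$ and all $k\geq k(J)$.}
\end{equation}
Under (D) this follows from \eqref{eq:finiteD}. Under (U), choose a closed point $x_k$ in
the centre of some $\nu_\alpha$ with $b_\alpha=1$. After passing to a subsequence, the $x_k$
lie on a subvariety $Z$ and eventually leave each proper closed subset of $Z$. By
Lemmas~\ref{lem:ascent} and~\ref{lem:cDV}, the local ring at the geometric generic point of
$Z$, on the base change of $X$, is $\ep$-stable for some $\ep>0$.

Fix $N$. Suppose that a point of $Z$ carries a flag ideal with $\ell(\sO/I_0)\leq N$ and
$\ch<\ep\rho/2$. Rescale it so that $\rho=\lceil2N/\ep\rceil$, and round its jumps up to
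integers. This raises $\ch$ by at most $N$, so the new ideal has $\ch<\ep\rho$. Such ideals
form a bounded family. The points carrying them therefore form a constructible subset of $Z$,
which misses the generic point.

Thus $x_k$ carries no such ideal for $k\gg0$. Now \eqref{eq:finite} gives
$\int_\mu^\infty d\geq\ep(1-\mu)/2$, as the other points contribute nonnegatively. This
proves \eqref{eq:head}.

Finally, fix $u$ disjoint intervals $(J,J']$, with all $J$ large. For each $k$, the sum in
\eqref{eq:tail} is at most $C/u$ for one of them. If $u$ is large, then \eqref{eq:tail} and
\eqref{eq:head} give $T\geq\ep/8$ for $k\gg0$, a contradiction.
\end{proof}

To prove \eqref{eq:b}, write
\[
\int\omega c=\sum_j\int_{S_j}\omega c_j+\sum_{j_0<j\leq k}\int_{\mu_j}^\infty\omega c_j^H .
\]
Let $\eta_0$ be small in terms of $\theta$. Then $S_j=\emptyset$ for $j>\theta k$, so the
first sum is at most $C\theta k\sum\gamma_j$. By \eqref{eq:b} for $H$, each term of the
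second sum is at most $Cj\phi_j$. For $j>\theta k$ it is even at most $\theta j\phi_j$,
because the restricted filtration is then $C\eta_0\theta^{-n}$-small. Hence
$\int\omega c\leq C\theta k(\Sigma+|[0,\rho)|)\leq C\theta kT$, with $C$ independent of
$\theta$.\qed

\subsection{Semistable closed points}

\begin{proposition}\label{prop:semi}
Suppose that $X$ is cDV at its non-closed points and semistable at its closed points. Then
$\int d\geq-Ck^{-2}\rho$ for every $\eta_0$-small filtration of level $k\gg0$.
\end{proposition}

\begin{proof}
We may assume that $F$ is divisorial, $\rho=1$ and $\int d<0$. As $H$ satisfies (D), we can
use \S\ref{ss:H} with any density.

Let $\mu$ be the least level with $c_k^H(\mu)=0$. As above, \S\ref{ss:finite} applies from
$\mu$ on. By \eqref{eq:finite} and semistability, $\int_\tau^\infty d\geq0$ for all
$\tau\geq\mu$. Hence $\mu>0$, and $\int_0^\tau d<0$ for these $\tau$.

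Take $\omega=\max\{\lambda,\mu\}^{-2/3}$. It is a positive superposition of the indicator
functions of the intervals $[0,\tau)$ with $\tau\geq\mu$, so $T<0$. Also $|[0,1)|\leq3$. By
\eqref{eq:apriori}, $\Sigma\leq C$ and $\int\omega d_-\leq C$.

For $k/2<j\leq k$ we have $c_j^H>0$ on $[0,\mu)$, and so
$\phi_j\geq|[0,\mu)|/C=\mu^{1/3}/C$. Therefore $\mu^{1/3}\leq C/k$, and
\[
\int d\geq-\int_0^\mu d_-\geq-C\mu^{2/3}\geq-Ck^{-2}.\qedhere
\]
\end{proof}

\section{Local stability implies asymptotic stability}\label{s:final}

\subsection{From small filtrations to arbitrary ones}

\begin{proposition}\label{prop:global}
In Set-up~\ref{setup} with $n\geq2$, suppose that there are $\eta,C>0$ such that
$\Ch(F)\geq w/Ck$ for all $\eta$-small filtrations of level $k\gg0$. Then, with a larger
$C$, the same holds for all filtrations of level $k\gg0$.
\end{proposition}

\begin{proof}
Rescale so that $w=k^n$. Then $c(\lambda)\leq k^n/\lambda$. By \eqref{eq:crude},
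$\psi\geq\Psi_k/2$ at some fixed level. By concavity, for each $a'>0$ there is therefore a
$\delta>0$ with $\psi(a')\geq3\delta k^n$. Now \eqref{eq:g} gives
\begin{equation}\label{eq:low}
g(\lambda)\geq\delta k^n\qquad\text{if }\lambda\geq a'\text{ and }
\dim F_\lambda R_k<\delta k^n .
\end{equation}
We deduce that, for fixed rational $0\leq a\leq b$,
\begin{equation}\label{eq:bounded}
\int_a^bg\geq-o(k^{n-1}).
\end{equation}
Indeed, the levels below $a'$ contribute at least $-Ca'k^{n-1}$, and those in \eqref{eq:low}
contribute positively. To the remaining interval we apply Theorem~\ref{thm:layer}(1), after a
shift, with $\Lambda=0$. Then let $k\to\infty$, $\sigma\to\infty$ and $a'\to0$, in this order.

Suppose that $\Ch(F)\leq o(k^{n-1})$ along a sequence. Fix a rational $b\geq1/\eta$. Shifts by
$b$ or more are $\eta$-small. So the hypothesis and \eqref{eq:bounded} give
$\int_b^\infty c=o(k^n)$, and hence $c(2b)=o(k^n)$.

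Fix a rational $a\in(0,b)$ with $aN_k\leq k^n/2$. By \eqref{eq:low} with $a'=a/2$, and by
\eqref{eq:bounded}, we must have $\dim F_aR_k\geq\delta k^n$. The interval $[a,2b]$ has
$\Omega\geq k^n/2-o(k^n)$. Theorem~\ref{thm:layer}(1), with $\beta=1/8b$ and $\sigma$ large,
gives $\int_a^{2b}g\geq\Lambda k^{n-1}/5$ for a fixed $\Lambda>0$. As
$\int_0^ag\geq-o(k^{n-1})$ and $\int_{2b}^\infty g\geq0$, this is a contradiction.
\end{proof}

\subsection{The obstruction at an arbitrary point}
Let $Z\subsetneq X$ be a subvariety of dimension $s$ with generic point $\xi$, and let
$\fa_\xi$ be a flag ideal of $\sO_{X,\xi}$. Extend its coefficients to ideal sheaves $I_i$
cosupported on $Z$. For $k\gg0$ let $F$ be generated by $F_iR_k=H^0(I_i(kL))$.

Let $\mathcal B$ be the exceptional divisor of the blow-up of $X\times\bP^1$ along
$\sum I_it^i$. By \cite[Prop.~2.6]{Mum77}, $(n+1)!\int v=-(kL-\mathcal B)^{n+1}$. The leading
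term of this polynomial in $k$ is $\binom{n+1}se(\fa_\xi)(L^s\cdot Z)k^s$. Computing $w$ from
Hilbert polynomials, we find
\begin{equation}\label{eq:necessary}
\Ch(F)=\ch(\fa_\xi)\frac{(L^s\cdot Z)}{s!}k^s+O(k^{s-1}),\qquad\rho_s(F)=\rho(\fa_\xi).
\end{equation}
For $s=0$ this is Mumford's computation.

\subsection{Proof of Theorem~\ref{thm:main2}}
We may assume that $L$ is very ample. Necessity follows from \eqref{eq:necessary}.

Conversely, assume (U) with $\omega=1$. By \eqref{eq:g} and \eqref{eq:b}, sufficiently small
filtrations satisfy $\Ch(F)\geq T/2\geq w/2k$. So Proposition~\ref{prop:global} applies. Let
$F$ be any filtration with $w=k^n$. Then $\Ch(F)\geq k^{n-1}/C$. Fix $b$ as in the previous
proof, and put $T_b=\int_b^\infty d$. By \eqref{eq:crude}, $\Ch(F)\geq T_b/2-Ck^{n-1}$.
Applying \eqref{eq:a} to the shift by $b$ gives
\[
\frac wk+\sum_sk^s\rho_s\leq Ck^{n-1}+CT_b\leq C\Ch(F).
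\]
This is the inequality of Definition~\ref{def:uniform}.\qed

\subsection{Proof of Theorem~\ref{thm:main1}}
Canonical singularities are klt, and they are Du Val in codimension two. So canonical models
of threefolds satisfy the more general hypothesis. Necessity is the case $s=0$ of
\eqref{eq:necessary}.

For sufficiency, let $L$ be a very ample multiple of $K_X$. Then $\vartheta_k\geq1/Ck$. Since
$\rho\leq w$, Proposition~\ref{prop:semi} and \eqref{eq:g} give
$\Ch(F)\geq(\vartheta_k-Ck^{-2})w\geq w/Ck$ for small filtrations. We conclude by
Proposition~\ref{prop:global}.\qed

\subsection{Proof of Theorem~\ref{thm:example}}
Let $Q$ be the projective cone over $(\bP^1\times\bP^1,\sO(6,9))$. Let $Y_0\to Q$ be the
blow-up of the vertex, with exceptional divisor $E$. Contract the ruling of $E$ on which $-E$
has degree $6$. The result is a $\bP(1,1,6)$-bundle $X_0$ over $\bP^1$, singular along a
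section $Z$. The morphism $X_0\to Q$ contracts only $Z$.

We have $K_{Y_0}=K_{X_0}-\frac23E$. A curve of the other ruling has degree $-9$ against $E$,
and degree $7$ against $K_{Y_0}$ by adjunction. Thus $K_{X_0}\cdot Z=1$, and $K_{X_0}$ is
ample over $Q$.

Let $X$ be the double cover of $X_0$ branched along the preimage of a general hypersurface
section of $Q$ of large even degree. Then $X$ is klt, $K_X$ is ample, and the singular locus
consists of two copies of $Z$. All local rings of positive dimension are semistable, by
Example~\ref{ex:cone} and Lemmas~\ref{lem:ascent} and~\ref{lem:cDV}.

Consider the filtration of $H^0(kK_X)$ defined by $I_Z+(t)$, for one copy of $Z$. We have
$w=h^0(Z,kK_X)=k+1$. Since $K_X\cdot E^2=-6$ and $E^3=108$,
\[
\int v=\frac16\int_0^1\big((kK_X)^3-(kK_X-xE)^3\big)\,dx
=\frac16\int_0^1(18kx^2+108x^3)\,dx=k+\frac92 .
\]
Therefore
\[
\Ch(F)=k+1-\Big(1-\frac3{2k}+O(k^{-2})\Big)\Big(k+\frac92\Big)=-2+O(1/k),
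\]
which is negative for $k\gg0$.\qed

\begin{thebibliography}{KMM87}

\bibitem[BMS08]{BMS08} M.~Blickle, M.~Musta\c t\u a and K.~E.~Smith, \emph{Discreteness and
rationality of $F$-thresholds}, Michigan Math. J. \textbf{57} (2008).

\bibitem[BC11]{BC11} S.~Boucksom and H.~Chen, \emph{Okounkov bodies of filtered linear
series}, Compos. Math. \textbf{147} (2011).

\bibitem[BHJ17]{BHJ17} S.~Boucksom, T.~Hisamoto and M.~Jonsson, \emph{Uniform K-stability,
Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier \textbf{67}
(2017).

\bibitem[Don01]{Don01} S.~K.~Donaldson, \emph{Scalar curvature and projective embeddings,
I}, J. Differential Geom. \textbf{59} (2001).

\bibitem[Gie77]{Gie77} D.~Gieseker, \emph{Global moduli for surfaces of general type},
Invent. Math. \textbf{43} (1977).

\bibitem[Han03]{Han03} D.~Hanes, \emph{Notes on the Hilbert--Kunz function}, J. Algebra
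\textbf{265} (2003).

\bibitem[KK12]{KK12} K.~Kaveh and A.~G.~Khovanskii, \emph{Newton--Okounkov bodies,
semigroups of integral points, graded algebras and intersection theory}, Ann. of Math.
\textbf{176} (2012).

\bibitem[KMM87]{KMM87} Y.~Kawamata, K.~Matsuda and K.~Matsuki, \emph{Introduction to the
minimal model problem}, Adv. Stud. Pure Math. \textbf{10} (1987).

\bibitem[Kem78]{Kem78} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math.
\textbf{108} (1978).

\bibitem[KT26]{KT26} S.~J.~Kov\'acs and B.~Taji, \emph{Asymptotic GIT-stability of
KSB-stable varieties}, arXiv preprint, October 2026.

\bibitem[LM09]{LM09} R.~Lazarsfeld and M.~Musta\c t\u a, \emph{Convex bodies associated to
linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem[LY24]{LY24} K.~L.~Lee and N.~Yotsutani, \emph{Asymptotic Chow stability of
uniformly K-stable toric varieties}, arXiv:2405.06883.

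\bibitem[Li26]{Li26} Z.~Li, \emph{Chow stability of polarized K3 surfaces with ADE
singularities}, arXiv:2611.17901.

\bibitem[MS25]{MS25} L.~Ma and I.~Smirnov, \emph{Lech--Mumford constant and stability of
local rings}, arXiv:2508.19893.

\bibitem[Mum77]{Mum77} D.~Mumford, \emph{Stability of projective varieties}, Enseign. Math.
\textbf{23} (1977).

\bibitem[Oda12]{Oda12} Y.~Odaka, \emph{The Calabi conjecture and K-stability}, Int. Math.
Res. Not. (2012).

\bibitem[RS78]{RS78} D.~Rees and R.~Y.~Sharp, \emph{On a theorem of B.~Teissier on
multiplicities of ideals in local rings}, J. London Math. Soc. \textbf{18} (1978).

\bibitem[WX14]{WX14} X.~Wang and C.~Xu, \emph{Nonexistence of asymptotic GIT
compactification}, Duke Math. J. \textbf{163} (2014).

\bibitem[YZ18]{YZ18} X.~Yuan and T.~Zhang, \emph{Effective bounds of linear series on
algebraic varieties and arithmetic varieties}, J. Reine Angew. Math. \textbf{736} (2018).

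\end{thebibliography}

\end{document}
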